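\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\Fq{\mathbf F_q}
\newcommand\CF{\mathcal F}
\newcommand\CL{\mathcal L}
\newcommand\CM{\mathcal M}
\newcommand\CO{\mathcal O}
\newcommand\CV{\mathcal V}
\newcommand\CW{\mathcal W}
\newcommand\CB{\mathcal B}
\newcommand\bc{\mathbf c}
\newcommand\Fg{\mathfrak g}
\newcommand\Fh{\mathfrak h}
\newcommand\Om{\Omega}
\newcommand\iv{^{-1}}
\newcommand\lp{\langle}
\newcommand\rp{\rangle}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\ind{\operatorname{ind}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Wh{\operatorname{Wh}}
\newcommand\pr{\operatorname{pr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\Spin{\operatorname{Spin}}
\newcommand\ev{\operatorname{ev}}
\newcommand\od{\operatorname{od}}
\newcommand\para[1]{\par\medskip\textbf{#1}\ }
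\newenvironment{stm}[1]{\par\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}

\begin{document}
\title[Characters and character sheaves]{Irreducible characters and character
sheaves of finite reductive groups with arbitrary centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\Fq$ of good characteristic, with
arbitrary centre. For every $q$ we determine the transition matrix between the
irreducible characters of $G^F$ and the characteristic functions of character
sheaves, leaving no scalar undetermined. The matrix of any family is that of a
cuspidal family of a Levi subgroup, and the characters in a cuspidal family are
projections of Kawanaka characters. The character table of $G^F$, in particular
that of a finite spin group, is thereby reduced to generalized Green functions.
\end{abstract}
\maketitle

\setcounter{section}{-1}
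\section{Introduction}

Let $G$ be a connected reductive group over $\Fq$, of characteristic $p$, with
Frobenius map $F$. The space of class functions on $G^F$ has two orthonormal
bases: the irreducible characters, and the characteristic functions $\chi_A$ of
the $F$-stable character sheaves $A$. The values of the $\chi_A$ are given by
generalized Green functions, so what one needs for the character table is the
transition matrix between the two bases. Lusztig's conjecture predicts this
matrix up to one scalar for each $A$, and these scalars have to be found too.

For groups with connected centre the conjecture was proved by Shoji [S1]. The
scalars were found for classical groups in characteristic 2 in [S3], and in many
cases for exceptional groups (see [GM], [H]). For groups with disconnected
centre, the problem was solved by Waldspurger [W] for symplectic and orthogonal
groups with $p,q$ large, by Shoji [S2] for $SL_n$ with $p$ not too small, and by
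Bonnaf\'e [B] for $SL_n$ and $SU_n$ with $q$ large. We know of no solution in the
literature for spin groups, even for large $q$.

In this paper we determine the transition matrix for every $G$ in good
characteristic, with no condition on the centre or on $q$. The matrix has one
block for each family. We single out a short list of families, called cuspidal.
In a cuspidal family each irreducible character occurs in exactly one of the
Kawanaka characters $K_x$ attached to its wave front set, and is the projection of
$K_x$ to the family (Theorem 3.2). Thus
\[
 \rho_x=\sum_A\lp K_x,\chi_A\rp\,\chi_A ,
\]
where $A$ runs over the family, and the coefficients are computable. The block of
any other family equals that of a family of a proper Levi subgroup (Theorem 3.4).
For a cuspidal character sheaf on a simply connected group, the result takes the
form of a non-abelian Fourier transform, and the scalar is an explicit Gauss sum
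(Theorem 7.2).

The characters $K_x$ are the modified generalized Gelfand-Graev characters of
[K2], where a statement of the type of Theorem 3.2 was conjectured. A version for
unipotent characters was proved by Brunat, Dudas and Taylor [BDT]. The idea of
fixing the scalars by inner products with the $K_x$ is that of Shoji [S2]. The
passage from large to small $q$ by varying the field also follows [S1], [S2].
The comparison of component groups with denominators of character degrees goes
back to Lusztig, and was exploited in [GH], [T1]. The reduction to Levi subgroups
extends that of [L1, 8.1]; compare [L6].

The main new point is Proposition 2.6. By means of Asai's twisting operator, it
deduces the decomposition of all the $K_x$ on a family from a property of one
irreducible character. It replaces the long computation of inner products in
[S2]. It applies also to spin groups, where the component group of the wave front
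set can be arbitrarily large compared with the family.

We do not treat bad primes, and we do not discuss the definition of almost
characters by Shintani descent. Generalized Green functions are computed by the
algorithm of [L2, \S24]. For the normalizations involved in that algorithm we
refer to [S4], [LS].

\par\bigskip\noindent
{\bf Some notations.}
We identify $\bar{\mathbf Q}_l$ with $\mathbf C$. A superscript $(m)$ indicates
that $F$ is replaced by $F^m$. A sum $\sum_i c_i\alpha_i^m$ with finitely many
terms and $\alpha_i\ne0$ is called an exponential sum in $m$. If it vanishes for
all large $m\equiv1$ modulo some integer, then it vanishes for $m=1$. Throughout,
$p$ is good for $G$. As in [T2, \S2], we may assume that the simply connected
covering of the derived group is separable.

\par\bigskip
{\bf Contents}
\par\medskip
1. Families of characters and of character sheaves\par
2. Kawanaka characters\par
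3. Main results\par
4. Cuspidal families of simple groups\par
5. Proof of Theorem 3.2\par
6. Proof of Theorem 3.4\par
7. Cuspidal character sheaves

\section{Families of characters and of character sheaves}

\para{1.1.}
Let $T\subset B$ be an $F$-stable maximal torus and Borel subgroup, and let $W$ be
the Weyl group. For a Kummer local system $\CL$ on $T$, let $W_\CL$ be its
stabilizer in $W$. Let $W^0=W^0_\CL$ be the subgroup generated by the reflections
whose coroot pulls $\CL$ back to a trivial local system. A \emph{family} of $G$ is
a $W$-orbit $\CF$ of pairs $(\CL,\bc)$, where $\bc$ is a family in $\Irr W^0$ in
the sense of [L1]. We fix a representative $(\CL,\bc)$ and a positive system for
$W^0$. The stabilizer of $(\CL,\bc)$ in $W$ is $W^0\rtimes\Om$, where $\Om$
preserves the positive system. We say that $E\in\Irr W_\CL$ belongs to $\CF$ if
its restriction to $W^0$ contains a member of $\bc$.

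Assume that $\CF$ is $F$-stable. Each $w\in W$ such that $wF$ fixes $\CL$ gives a
character $\theta_w$ of $T_w^F$. Let $E\in\Irr W_\CL$ be stable under these $wF$,
and extend it so that they act with finite order. Put
\[
 R_E=|W_\CL|\iv\sum_w\Tr(wF,E)\,R^G_{T_w}(\theta_w).
\]
The $R_E$ form an orthonormal basis of the space of uniform functions. Let
$\Irr_\CF G^F$ be the set of constituents of the $R_E$ with $E$ in $\CF$, and let
$\CV_\CF$ be its span. These sets form a partition of $\Irr G^F$ ([L1], [L3]). We
write $\pr_\CF$ for the orthogonal projection on $\CV_\CF$.

\para{1.2.}
The set of character sheaves is also partitioned into subsets $\widehat G_\CF$
([L2, 16.7, 17.13]). Weil structures on character sheaves will be pure of weight
$\dim G$. The $\chi_A$ then form an orthonormal basis of the class functions
([L2, \S25]).

Let $I_{w,\CL}$ be the simple perverse sheaf on $\overline{BwB}$ attached to
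$\CL$. For $w\in W_\CL$ it is equivariant for conjugation by $B$, and its average
$\operatorname{Av}(I_{w,\CL})$ over $G/B$ is, up to shift, the semisimple complex
$\bar K_w^\CL$ of [L2]. Families correspond to two-sided cells of pairs $(w,\CL)$.
We order them so that the $I_{w,\CL}$ in cells $\le\CF$ generate an ideal under
convolution. We use the following two facts.

\par\smallskip\noindent
(1.2.1) If $(w,\CL)$ is in the cell $\CF$, all constituents of $\bar K^\CL_w$ lie
in families $\le\CF$. Every $A\in\widehat G_\CF$ occurs in some such
$\bar K_w^\CL$ ([L2, \S16, 23.1]).

\par\smallskip\noindent
(1.2.2) Let $E$ belong to $\CF$, and let $A_E$ be the corresponding summand of
$\ind_T^G\CL[\dim T]$. Then $A_E\in\widehat G_\CF$, and
$R_E=(-1)^{\dim T}\chi_{A_E}$ for the Weil structure given by the extension of
$E$.

\par\smallskip\noindent
For connected centre, (1.2.2) is contained in [S1]. The general case follows by
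restriction from a regular embedding.

\begin{stm}{Proposition 1.3.}
The $\chi_A$ with $A\in\widehat G_\CF^F$ form a basis of $\CV_\CF$.
\end{stm}
\begin{proof}
Let $A\in\widehat G_\CF$, and let $A'$ be any character sheaf. Up to shift, $A$ is
a direct summand of $\operatorname{Av}(I)$ for some $I=I_{w,\CL}$ in the cell
$\CF$. Hence the convolution $A'*A$ is a summand of $\operatorname{Av}(A'*I)$.
Since $I$ is equivariant under translation by the unipotent radical of $B$, we may
replace $A'$ in $A'*I$ by its convolution with the constant sheaf on that group.
The latter complex is built from sheaves $I_{y,\CL'}$ by [MV]. So the perverse
constituents of $A'*I$ lie in cells $\le\CF$. By (1.2.1), those of $A'*A$ are
character sheaves in families $\le\CF$.

It follows that the span of the $\chi_A$ in families $\le\CF$ is an ideal of the
convolution algebra of class functions. It is therefore spanned by irreducible
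characters. The same holds with $<$ in place of $\le$, and hence, by
orthogonality, for the span $\CV'_\CF$ of the $\chi_A$ in $\CF$. Thus each
irreducible character lies in one of the $\CV'_\CF$. By (1.2.2), a member of
$\Irr_\CF G^F$ is not orthogonal to $\CV'_\CF$. Hence $\CV'_\CF=\CV_\CF$.
\end{proof}

\para{1.4.}
We recall generalized Gelfand-Graev characters ([K1], [T2]). Fix a non-trivial
additive character $\psi$ of $\Fq$, and an invariant form $\kappa$ on
$\Fg=\operatorname{Lie}G$ as in [T2]. Let $e\in\Fg^F$ be nilpotent. We grade $\Fg$
by the inverse of a cocharacter over $\Fq$ associated to $e$, so that
$e\in\Fg_{-2}$. (Our $e$ is the element $-N^*$ of [S2].) Let $G_0$ and $U_i$
$(i\ge1)$ be the connected subgroups with Lie algebras $\Fg_0$ and $\Fg_{\ge i}$.
For $v\in U_2^F$ with image $v_2\in\Fg_2$, put $\lambda(v)=\psi(-\kappa(e,v_2))$.
There is a unique $\eta\in\Irr U_1^F$ lying over $\lambda$, and
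$\Gamma_e=\Ind_{U_1^F}^{G^F}\eta$. For an $F$-stable nilpotent orbit $\CO$ put
\[
 \Gamma_\CO=\sum_{e\in\CO^F/G^F}|A_G(e)^F|\iv\,\Gamma_e ,
\]
where $A_G(e)$ is the component group of the centralizer.

Let $\CB_e$ be the Springer fibre and $d$ its dimension. On $H^{2i}(\CB_e)$ we
have $F=q^iF_0$ with $F_0$ of finite order. The Springer action is normalized to
be trivial on $H^0$. Lusztig's formula ([L5, Theorem 7.3], [T2]) shows that
$\Gamma_\CO$ is uniform, and that the Green functions $Q_{T_w}$ satisfy
\begin{equation*}\tag{1.4.1}
 \lp Q_{T_w},\Gamma_e\rp=\sgn(w)\sum_{i=0}^d q^{d-i}\Tr(wF_0,H^{2i}(\CB_e)).
\end{equation*}
Both statements are insensitive to the centre. So in type $A$ one may work with
$GL_n$, and they hold for all good $p$.

Let $E_{\rm sp}$ be the special character in $\bc\otimes\sgn$. Then
$j_{W^0}^W(E_{\rm sp})$ is the Springer representation $E_\CO$ of an orbit $\CO$
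with the trivial local system. This orbit is the \emph{wave front set} of $\CF$.
By [L5, \S\S10, 11] and [T2] we have the following.

\par\smallskip\noindent
(1.4.2) If $E_1\in\bc\otimes\sgn$, every constituent of $\Ind_{W^0}^WE_1$ is
attached to an orbit of dimension $\le\dim\CO$. Every $\rho\in\Irr_\CF G^F$ occurs
in $\Gamma_e$ for some $e\in\CO^F$.

\par\smallskip\noindent
We put
\[
 f=f_\CF=\pr_\CF\Gamma_\CO=\sum_{\rho\in\Irr_\CF G^F}c_\rho\,\rho .
\]
The $c_\rho$ are positive rational numbers.

\begin{stm}{Lemma 1.5.}
Exactly one $E$ belonging to $\CF$ occurs in $E_\CO\otimes\sgn$. Its restriction
to $W^0$ contains just one member of $\bc$, with multiplicity one. For a suitable
extension of $E$ we have $f^{(m)}=R_E^{(m)}$ for all $m$. In particular
$\sum_\rho c_\rho^2=1$.
\end{stm}
\begin{proof}
The $b$-invariant of $E_\CO$ is $d$, and all members of $\bc\otimes\sgn$ other
than $E_{\rm sp}$ have larger $b$-invariant. So only $E_{\rm sp}$ occurs in
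$E_\CO$, and it occurs once. This gives the first two assertions.

Let $E'$ belong to $\CF$. For $i<d$, the constituents of $H^{2i}(\CB_e)$ are
attached to orbits larger than $\CO$. By (1.4.2) they do not contribute to
$\lp R_{E'},\Gamma_e\rp$. Averaging over the rational orbits replaces
$H^{2d}(\CB_e)$ by its $A_G(e)$-invariants. Thus $\lp R_{E'},\Gamma_\CO\rp$ is the
trace of $F_0$ on $(E'\otimes\sgn\otimes E_\CO)^{W_\CL}$. This space is a line if
$E'=E$, and is zero otherwise. We choose the extension for which $F_0$ acts
trivially on the line.
\end{proof}

\section{Kawanaka characters}

\para{2.1.}
For $a\in G$ put $F_a=\operatorname{ad}(a)\circ F$. A class function $\varphi$ on
$G^F$ defines a class function on $G^{F_a}$ by $\varphi(a,g)=\varphi(ygy\iv)$,
where $y\iv F(y)=a$. In this way class functions are identified with functions on
pairs $(a,g)$, $g\in G^{F_a}$, which are invariant under
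\begin{equation*}\tag{2.1.1}
 (a,g)\mapsto(yaF(y)\iv,\,ygy\iv)\qquad(y\in G).
\end{equation*}
The twisting operator is the invertible operator
$(\Theta\varphi)(a,g)=\varphi(ga,g)$. Each $\chi_A$ is an eigenvector of $\Theta$
(see [S1, I, \S3]). Indeed, the action of $g$ on the stalk at $g$ defines an
automorphism of the simple object $A$. By Proposition 1.3,
\begin{equation*}\tag{2.1.2}
 \Theta(\CV_\CF)=\CV_\CF .
\end{equation*}

\para{2.2.}
Let $\CF$ be an $F$-stable family with wave front set $\CO$, and fix $e\in\CO^F$.
Put
\[
 R=Z_{G_0}(e),\qquad D=R^0,\qquad \bar R=R/D=A_G(e).
\]
In the rest of this section we assume:

\par\smallskip\noindent
(2.2.1) $D$ is a torus, and either $p$ is odd or $\Fg_1=0$.

\par\smallskip\noindent
As $p$ is good, all elements of $R$ are then semisimple. For $a\in R$, the map
$F_a$ preserves the data of 1.4. The $F$-conjugacy classes in $R$ correspond to
the $G^F$-orbits in $\CO^F$. We extend $\eta$ to $R^{F_a}U_1^{F_a}$ by the Weil
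representation of the symplectic space $\Fg_1^{F_a}$, and trivially if $\Fg_1=0$
([K2], [BDT]).

Let $\CM$ be the set of pairs $x=(a,\sigma)$, where $a$ runs over representatives
of the $F$-conjugacy classes in $R$, and $\sigma\in\Irr R^{F_a}$. The
\emph{Kawanaka character} attached to $x$ is
\[
 K_x=\Ind_{R^{F_a}U_1^{F_a}}^{G^{F_a}}(\sigma\otimes\eta),
\]
regarded as a character of $G^F$. We have
\begin{equation*}\tag{2.2.2}
 \Gamma_\CO=\sum_{x\in\CM}c_xK_x,\qquad c_x=\sigma(1)/|\bar R^{F_a}| .
\end{equation*}

Consider the space of functions on pairs $(a,s)$, with $a\in R$ and
$s\in R^{F_a}$, which are invariant under (2.1.1) for $y\in R$. It is the direct
sum of the spaces of class functions on the groups $R^{F_a}$, and $\CM$ is an
orthonormal basis of it. For a class function $\varphi$ on $G^F$, define an
element of this space by
\[
 \Wh\varphi(a,s)=|U_1^{F_a}|\iv\sum_{v\in U_1^{F_a}}\varphi(a,sv)\,
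 \overline{\eta(sv)} .
\]
By Frobenius reciprocity, $\lp\Wh\varphi,x\rp=\lp\varphi,K_x\rp$.

\para{2.3.}
Let $s\in R^{F_a}$ and $H=Z_G^0(s)$. The cocharacter of 1.4 is associated to $e$
in $H$ as well ([FR]). Put $V=(s-1)\Fg_1$. Let $\varepsilon(s)=\pm1$ be the
quadratic character of $\Fq^*$ evaluated at $(-1)^{\dim V/2}\det(s-1,V)$, with
$\varepsilon(s)=1$ if $V=0$. This is the trace of $s$ in the Weil representation
of $V$ ([Th]), and it does not depend on $a$. For $v\in(U_1\cap H)^{F_a}$ we
therefore have $\eta(sv)=\varepsilon(s)\eta^H(v)$, where $\eta^H$ is the analogue
of $\eta$ for $H$. Since $s$ has order prime to $p$, a class function has the same
mean value on $sU_1^{F_a}$ as on $s(U_1\cap H)^{F_a}$. Hence
\begin{equation*}\tag{2.3.1}
 \Wh\varphi(a,s)=\varepsilon(s)\,
 \lp\varphi(a,s\,\cdot\,),\Gamma_e^H\rp_{H^{F_a}} .
\end{equation*}
This is a form of the character formula in [K2] and [S2, Proposition 3.5].

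\begin{stm}{Lemma 2.4.}
We have $\Wh(\Theta\varphi)(a,s)=\Wh\varphi(sa,s)$.
\end{stm}
\begin{proof}
The maps $F_a$ and $F_{sa}$ agree on $H$. Let $v\in H^{F_a}$ be unipotent. Since
$p$ is good for $H$, we have $v\in Z_H^0(v)$ ([SS, III, 3.15]). Lang's theorem in
this group shows that $(vsa,sv)$ and $(sa,sv)$ are conjugate under (2.1.1). So
$(\Theta\varphi)(a,sv)=\varphi(sa,sv)$, and we apply (2.3.1).
\end{proof}

Let $\CM_\CF$ be the set of $x\in\CM$ such that $\pr_\CF K_x\ne0$. Equivalently,
$\lp f,K_x\rp\ne0$.

\begin{stm}{Lemma 2.5.}
We have $\sum_{x\in\CM_\CF}c_x^2\le1$, and the following are equivalent.
\begin{enumerate}
\item[(i)] $\Wh$ maps $\Irr_\CF G^F$ bijectively onto $\CM_\CF$.
\item[(ii)] $\sum_{x\in\CM_\CF}c_x^2\ge1$.
\item[(iii)] $\lp f,K_x\rp\le c_x$ for all $x\in\CM$.
\end{enumerate}
\end{stm}
\begin{proof}
The matrix $M=(\lp\rho,K_x\rp)$, with $\rho\in\Irr_\CF G^F$ and $x\in\CM_\CF$, has
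non-negative integer entries and no zero row or column. Put $b_x=\lp f,K_x\rp$.
By (2.2.2),
\[
 b_x=\sum_{x'}({}^t\!MM)_{xx'}\,c_{x'}\ge c_x\qquad(x\in\CM_\CF).
\]
Equality holds for all $x$ if and only if ${}^t\!MM=1$, that is, if and only if
$M$ is a permutation matrix. On the other hand
$\sum b_xc_x=\lp f,\Gamma_\CO\rp=1$ by Lemma 1.5. The lemma follows.
\end{proof}

The restriction of $\Wh f(a,\cdot)$ to $D^{F_a}$ is a combination of linear
characters with non-negative coefficients. We consider the condition

\par\smallskip\noindent
$(*)$ For each $a\in R$, the function $\Wh f(a,\cdot)$ vanishes outside $D^{F_a}$,
and these coefficients are at most $1$.

\par\smallskip\noindent
It implies (iii) of Lemma 2.5, because it gives
\[
 \lp f,K_x\rp=|\bar R^{F_a}|\iv\lp\Wh f(a,\cdot),\sigma\rp_{D^{F_a}}\le c_x .
\]

\begin{stm}{Proposition 2.6.}
Suppose that some $\rho_0\in\Irr_\CF G^F$ satisfies
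$\Wh\rho_0=(a_0,\sigma_0)\in\CM$, where $F_{a_0}$ acts trivially on $\bar R$ and
$\sigma_0$ is multiplicity free on $D^{F_{a_0}}$. Then $(*)$ holds, and
$\Wh f(a,1)\le\sigma_0(1)$ for all $a$.
\end{stm}
\begin{proof}
Replacing $F$ by $F_{a_0}$, we assume that $a_0=1$. The $F$-conjugacy classes of
$R$ are then the conjugacy classes of $\bar R$, and we represent them by elements
$a\in R^F$. Let $\Xi$ be the set of characters of $D^F$ occurring in $\sigma_0$.
It is a single $\bar R$-orbit. The weight spaces of $\sigma_0$ are lines, so the
function $t\mapsto\sigma_0(at)$ on $D^F$ involves exactly the characters in the
fixed point set $\Xi^a$.

Put $g=\Wh(\Theta\iv\rho_0)$. By Lemma 2.4, $g(a,s)=\Wh\rho_0(s\iv a,s)$. Hence
$g(a,\cdot)$ is supported on the single coset $aD^{F_a}$. For $y\in D$ put
\[
 t(y)=yF(y)\iv,\qquad t'(y)=(a\iv ya)F(y)\iv .
\]
These are isogenies of $D$. One checks at once that $t(y)\in D^{F_a}$ if and only
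if $t'(y)\in D^F$. Let $Y$ be the finite group of all such $y$. The element $y$
carries the pair $(t(y)\iv,at(y))$ to $(1,at'(y))$, so that
\[
 g(a,at(y))=\sigma_0(at'(y))\qquad(y\in Y).
\]
Let $\Xi_a$ be the set of characters of $D^{F_a}$ involved in $t\mapsto g(a,at)$.
Both $t:Y\to D^{F_a}$ and $t':Y\to D^F$ are surjective homomorphisms. Counting the
characters of $Y$ involved in the last identity, we get $|\Xi_a|=|\Xi^a|$.

Let $\mathcal J_a$ be the span of the matrix coefficients of all $\sigma$ such
that $(a,\sigma)\in\CM_\CF$. It is stable under left and right translations, and
it contains $g(a,\cdot)$ by (2.1.2). Hence, for every $\xi\in\Xi_a$ and every
$r\in R^{F_a}$, it contains the function $rt\mapsto\xi(t)$ on $rD^{F_a}$, extended
by zero. Therefore $\dim\mathcal J_a\ge|\Xi^a|\,|Z_{\bar R}(a)|$, and
\[
 \sum_{x\in\CM_\CF}c_x^2=\sum_a\frac{\dim\mathcal J_a}{|Z_{\bar R}(a)|^2}
 \ \ge\ \sum_a\frac{|\Xi^a|}{|Z_{\bar R}(a)|}=1,
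\]
since $\bar R$ is transitive on $\Xi$. So the conditions of Lemma 2.5 hold, the
inequality is an equality, and the above functions span $\mathcal J_a$.

We now have $\Wh f=\sum_{x\in\CM_\CF}c_x\,x$. Thus $\Wh f(a,\cdot)$ is
$|D^{F_a}|$ times the orthogonal projection on $\mathcal J_a$ of the delta
function at $1$. This is $\sum_{\xi\in\Xi_a}\xi$, extended by zero.
\end{proof}

\section{Main results}

\para{3.1.}
The irreducible Weyl groups which have a cuspidal family in the sense of
[L1, 8.1] are those of type
\[
 B_{k^2+k}=C_{k^2+k}\ (k\ge1),\quad D_{d^2}\ (d\ge2),\quad
 G_2,\ F_4,\ E_6,\ E_7,\ E_8 .
\]
In each case this family is unique and is stable under $\otimes\sgn$. The finite
group attached to it has order $2^k$, $2^{d-1}$, $6$, $24$, $6$, $2$, $120$
respectively. A \emph{staircase} family is the family of a symmetric group given
by a partition $(h,h-1,\dots,1)$.

We call a family $\CF$ of $G$ \emph{cuspidal} if it satisfies the following two
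conditions.

\par\smallskip\noindent
(3.1.1) $W^0\Om$ fixes no non-zero vector in the span of the roots of $G$.

\par\smallskip\noindent
(3.1.2) For each irreducible factor $W_1$ of $W^0$, either the component of $\bc$
is cuspidal, or it is a staircase family and the stabilizer of $W_1$ in $\Om$ acts
non-trivially on $W_1$.

\begin{stm}{Theorem 3.2.}
Let $\CF$ be an $F$-stable cuspidal family, with $p$ good and $q$ arbitrary. Then
(2.2.1) holds. For $x\in\CM_\CF$, the projection $\rho_x=\pr_\CF K_x$ is an
irreducible character, and $x\mapsto\rho_x$ is a bijection from $\CM_\CF$ onto
$\Irr_\CF G^F$. Thus $\Wh$ is an isometry on $\CV_\CF$, and
\[
 \rho_x=\sum_{A\in\widehat G_\CF^F}\lp K_x,\chi_A\rp\,\chi_A .
\]
\end{stm}

\para{3.3.}
Let $L$ be an $F$-stable Levi subgroup of a parabolic subgroup which need not be
$F$-stable, and let $A'$ be an $F$-stable character sheaf on $L$. We recall from
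[L2, \S\S8, 10] how a Weil structure on $A'$ gives one on $\ind_L^GA'$.

There is an $F$-stable cuspidal character sheaf on an $F$-stable Levi subgroup of
$L$ whose induced complex $\mathcal K_L$ on $L$ contains $A'$. Let $\mathcal K_G$
be its induced complex on $G$. Both complexes have natural Weil structures, and
$\mathcal A=\End\mathcal K_L$ is a subalgebra of $\End\mathcal K_G$. For a simple
$\mathcal A$-module $V$ we have $A'=\Hom_{\mathcal A}(V,\mathcal K_L)$ and
$\ind_L^GA'=\Hom_{\mathcal A}(V,\mathcal K_G)$. A Weil structure on $A'$ amounts
to an action of $F$ on $V$, and so it gives one on $\ind_L^GA'$. This structure is
pure of weight $\dim G$ and is compatible with powers of $F$.

By [L4, Proposition 9.2] and the transitivity of twisted induction,
\begin{equation*}\tag{3.3.1}
 R_L^G(\chi_{A'})=\chi_{\ind_L^GA'}\qquad\text{if $q$ is large.}
\end{equation*}
If $A'$ comes from a torus, this holds for all $q$ by (1.2.2). A version of
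(3.3.1) for all $q$ was recently obtained in [GRV]; we shall not need it.

\begin{stm}{Theorem 3.4.}
Let $\CF$ be an $F$-stable family which is not cuspidal, with $p$ good and $q$
arbitrary. There are a proper $F$-stable Levi subgroup $L$ and an $F$-stable
family $\CF'$ of $L$, constructed in 6.3, with the following properties.
\begin{enumerate}
\item[(i)] For $A'\in\widehat L_{\CF'}$, the complex $\ind_L^GA'$ has exactly one
constituent $A$ in $\widehat G_\CF$, and its multiplicity is one. The map
$A'\mapsto A$ is a bijection $\widehat L_{\CF'}\to\widehat G_\CF$ commuting
with $F$.
\item[(ii)] The number $\delta=\lp R_L^Gf_{\CF'},f_\CF\rp$ is $\pm1$. Give $A$ the
Weil structure inherited from $A'$. Then the linear map
$\chi_{A'}\mapsto\delta\chi_A$ carries $\Irr_{\CF'}L^F$ onto $\Irr_\CF G^F$.
\end{enumerate}
\end{stm}

Applying Theorem 3.4 repeatedly to any $F$-stable family $\CF$, we arrive at a
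cuspidal family $\CF_0$ of an $F$-stable Levi subgroup $L_0$. We also obtain a
bijection $A\leftrightarrow A_0$ between character sheaves with Weil structures,
and a sign $\delta$.

\begin{stm}{Corollary 3.5.}
The irreducible characters of $G^F$ in the family $\CF$ are the functions
\[
 \delta\sum_{A\in\widehat G_\CF^F}\lp K_x,\chi_{A_0}\rp_{L_0^F}\ \chi_A
 \qquad(x\in\CM_{\CF_0}),
\]
and each of them is obtained once.
\end{stm}

The evaluation of the coefficients is discussed in 7.3. Note that Theorem 3.2 does
not extend to all families. For instance, for odd $q$ the Steinberg character of
$SL_2(\Fq)$ occurs in two Kawanaka characters.

\section{Cuspidal families of simple groups}

\para{4.1.}
In this section $G$ is simple and simply connected, and $\CF$ is cuspidal. Put
$n_\CF=|\mathcal G_\bc|\,|\Om|$, where $\mathcal G_\bc$ is the finite group
attached to $\bc$.

We represent $\CL$ by a point of the fundamental alcove for the dual group. Then
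$W^0$ is the Weyl group of a proper subdiagram of the affine Dynkin diagram of the
dual group. The group $\Om$ is a subgroup of the quotient of the weight lattice by
the root lattice, acting on the diagram in the usual way. Condition (3.1.1) says
that $\Om$ is transitive on the complement of the subdiagram.

Write $\ev(j)=(2j,\dots,4,2)$ and $\od(j)=(2j-1,\dots,3,1)$. Put $X_t=C_{k^2+k}$
if $t=2k+1$, and $X_t=D_{d^2}$ if $t=2d$. Factors of rank $\le0$, and $D_1$, are
trivial. All parameters below are integers $\ge0$.

\begin{stm}{Lemma 4.2.}
Every cuspidal family of $G$ appears in the table below. In the row $(\dagger)$ we
have $N=t^2+h(h+1)$ and $b=h(h+1)/2$, and $b$ is even if $t=0$. Condition (2.2.1)
always holds. We have $|\bar R|=n_\CF$, except possibly in the row $(\dagger)$
with $h>t$.
\end{stm}
{\footnotesize
\[
\begin{array}{l|l|l|l|l}
G&W^0&|\Om|&n_\CF&\CO\\ \hline
SL_n,\ p\nmid n&1&n&n&\text{regular}\\
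Sp_{2n}&D_{d^2}B_{k^2+k}&2\ (1\text{ if }d=0)&2^{k+d}&
   \ev(k+d)\cup\ev(\max(k-d,d-k-1))\\
\Spin_{2n+1}&C_{k^2+k}C_{l^2+l},\ k>l&1&2^{k+l}&\od(k+l+1)\cup\od(k-l)\\
\Spin_{2n}&D_{d^2}D_{l^2},\ d>l&2\ (1\text{ if }l=0)&2^{d+l-1}&
   \od(d+l)\cup\od(d-l)\\
\Spin_N\ (\dagger)&X_tA_{b-1}X_t&2\ (4\text{ if }t>0\text{ even})&
   2^{\max(t,1)}&\text{see (4.2.1)}\\
G_2&G_2&1&6&G_2(a_1)\\
F_4&F_4&1&24&F_4(a_3)\\
E_6&E_6&1&6&D_4(a_1)\\
E_6&D_4&3&6&E_6(a_3)\\
E_7&E_7&1&2&A_4+A_1\\
E_7&E_6&2&12&E_7(a_5)\\
E_8&E_8&1&120&E_8(a_7)
\end{array}
\]}
\begin{proof}
In type $A$, the group $\Om$ acts by rotations, so (3.1.2) forces $W^0=1$.

In types $B,C,D$, there are two possibilities. If no element of $\Om$ exchanges
the two ends of the diagram, removing an orbit leaves one classical factor at each
end. Otherwise it leaves two isomorphic classical factors, and between them a
factor of type $A$ which is reversed by $\Om$. Cuspidal families are unique and
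stable under graph automorphisms, so $\Om$ is the full stabilizer of the point in
the alcove. This gives the classical rows.

In the exceptional types with $\Om=1$, a proper subsystem obtained by removing one
node has a factor of type $A$, or is $B_4$ or $D_8$. None of these satisfies
(3.1.2). If $\Om\ne1$, the subdiagrams which are not in the table either have
factors of type $A$ permuted freely by $\Om$, or are of type $A_7$, which has no
staircase family.

The orbit $\CO$ is found by $j$-induction; see [C, Chapters 11, 13]. In classical
types, interleave the two partitions which label a special character. The
cuspidal families of $B_{k^2+k}$ and $D_{d^2}$ give the sequences
$(k,k,k-1,k-1,\dots,1,1)$ and $(d,d-1,d-1,\dots,1,1)$, and $j$-induction adds
such sequences. A sequence $(\mu_i)$ obtained in this way corresponds to the
Jordan type $(2\mu_i)$ in type $C$, to $(2\mu_1+1,2\mu_2-1,\dots)$ in type $B$,
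and to $(2\mu_1-1,2\mu_2+1,\dots)$ in type $D$. This gives the stated orbits, and
it gives $\od(t)$ for $X_tX_t$. In the row $(\dagger)$, the orbit is therefore
induced from $\od(t)$ and the staircase orbit of $GL_b$:
\begin{equation*}\tag{4.2.1}
 \CO\text{ is the orthogonal collapse of }\od(t)+\ev(h).
\end{equation*}
If $h\le t$, this partition consists of $t$ distinct odd parts. So $|\bar R|=2^t$
in the spin group. If $h>t$, it consists of $t$ distinct odd parts followed by
the parts $2(h-t)-1,\ 2(h-t)-5,\dots$, each taken twice.

In all classical rows, the parts have the same parity and multiplicity at most 2.
So $e$ is even and $D$ is a torus. The order of $\bar R$ is read off from the
Jordan type. Here one recalls that $A_G(e)$ is the same for $\Spin_N$ and $SO_N$
when an odd part is repeated. In the exceptional rows, $\bar R$ is
\[
 S_3,\quad S_4,\quad S_3,\quad \mathbf Z/6,\quad \mathbf Z/2,\quad
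 S_3\times\mathbf Z/2,\quad S_5
\]
respectively, and $D$ is a torus of dimension $0$ or $2$. The only orbit which is
not even is $A_4+A_1$, and there $p\ge5$.
\end{proof}

\begin{stm}{Lemma 4.3.}
After replacing $F$ by any sufficiently divisible power, there is
$\rho_0\in\Irr_\CF G^F$ with $c_{\rho_0}=1/n_\CF$. In the row $(\dagger)$, some
member of $\Irr_\CF G^F$ is moreover non-trivial on the kernel $\{1,z\}$ of
$\Spin_N\to SO_N$.
\end{stm}
\begin{proof}
Take a regular embedding $G\subset\widetilde G$ and an $F$-stable extension of
$\CL$. Let $\tilde\rho$ be the principal series character of $\widetilde G^F$
attached to the special member of $\bc$. By Lemma 1.5 and [L1, 4.23], we have
$c_{\tilde\rho}=1/|\mathcal G_\bc|$. By [L3], the restriction of $\tilde\rho$ to
$G^F$ is a sum of $|\Om|$ distinct conjugate characters. Their numbers $c_\rho$
are equal, and their sum is $c_{\tilde\rho}$. This gives $\rho_0$.

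The character $E$ of Lemma 1.5 is irreducible on $W^0$, since here
$W_\CL=W^0\Om$. So it does not vanish identically on any coset $W^0\omega$,
$\omega\in\Om$. For $w$ in this coset, the restrictions of $\theta_w$ and
$\theta_1$ to the centre differ by the character of the centre defined by
$\omega$. In the row $(\dagger)$, some $\omega$ exchanges the ends of the diagram.
It is the class of a spin weight, so $\omega(z)=-1$. Hence both values of the
central character at $z$ occur in $R_E$.
\end{proof}

\section{Proof of Theorem 3.2}

In 5.1--5.4, $G$ is simple and simply connected, and $\CF$ is cuspidal. We shall
prove $(*)$. The next lemma allows us to change the field.

\begin{stm}{Lemma 5.1.}
\begin{enumerate}
\item[(i)] Let $s\in R^F$. There is a finite dimensional space $\CW_s$ with an
action of $F$ such that $\Wh f^{(m)}(1,s)=\pm\Tr(F^m,\CW_s)$ for all $m$.
\item[(ii)] Assume that $e$ is even. There is a finite dimensional space
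$\bigoplus_\xi\CW_\xi$, graded by the Kummer local systems $\xi$ on $D$, with
compatible actions of $\bar R$ and $F$, such that
\[
 \Wh f^{(m)}(a,t)=\sum_\xi\Tr(aF^m,\CW_\xi)\,\xi(t)\qquad(t\in D^{aF^m}).
\]
Here $\xi$ runs over the local systems fixed by $aF^m$, which are identified with
the characters of $D^{aF^m}$.
\end{enumerate}
In both cases each eigenvalue of $F$ is a root of unity times $q^j$, for an
integer $j\ge0$.
\end{stm}
\begin{proof}
By Lemma 1.5 and (1.2.2), $f^{(m)}$ is the trace function of a direct summand
$\mathcal K$ of $\ind_T^G\CL$ which is independent of $m$. Let $H=Z_G(s)$, let
$W_H$ be its Weyl group, and let $\mathcal S_H$ be the Springer sheaf on the
unipotent variety $H_{\rm uni}$. The Borel subgroups containing $s$ form a
disjoint union of flag varieties of $H$. Hence the restriction of $\ind_T^G\CL$ to
$sH_{\rm uni}$ is a direct sum of copies of $\mathcal S_H$. So the restriction of
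$\mathcal K$ is $(V\otimes\mathcal S_H)^{W_H}$ for a $W_H$-module $V$, on which
$F$ acts with finite order. By (2.3.1) and (1.4.1), assertion (i) holds with
\begin{equation*}\tag{5.1.1}
 \CW_s=\bigoplus_i\bigl(V\otimes\sgn\otimes H^{2i}(\CB_e^H)\bigr)^{W_H},
\end{equation*}
where $F$ acts on the last factor as $q^{\dim\CB_e^H-i}F_0$.

For (ii), put $H=Z_G(D)$ and $D'=\{t\in D\mid Z_G(t)=H\}$. In the same way, the
restriction of $\mathcal K$ to $D'\times H_{\rm uni}$ is
$\bigoplus_\xi\xi\boxtimes(V_\xi\otimes\mathcal S_H)^{W_H}$. Define $\CW_\xi$ by
(5.1.1) with $V_\xi$ in place of $V$. The group $R$ normalizes $H$ and fixes $e$,
so it acts on $\bigoplus\CW_\xi$, and it does so through $\bar R$. The formula of
(ii) now holds for $t\in D'$.

To extend it to $D$, we may take $aF^m$ as the Frobenius map. So it suffices to
prove the formula for $a=1$ and all $m$. The number of characters of $D^{F^m}$
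involved on the left is at most $|\bar R|^2$, by the inequality in Lemma 2.5. Hence
the difference of the two sides involves at most $C$ characters, with $C$
independent of $m$. On a finite abelian group, a non-zero combination of $C$
characters is non-zero on a proportion at least $1/C$ of the group. The proportion
of $D^{F^m}$ lying outside $D'$ tends to $0$. So the formula holds for all large
$m$. Finally, fix $t$. As $e$ is even, the definition of $\Wh$ and the trace
formula show that the left side is an exponential sum in the degree of the field
extension. So is the right side. The formula therefore holds over every field.
\end{proof}

\para{5.2.}
Assume that $|\bar R|=n_\CF$, and replace $F$ by a sufficiently divisible power.
For $\rho_0$ as in Lemma 4.3, (2.2.2) gives
\[
 \sum_x\lp\rho_0,K_x\rp\,c_x=1/|\bar R| .
\]
Every $c_x$ is at least $1/|\bar R|$. Hence $\Wh\rho_0$ is a single pair
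$(a_0,\sigma_0)$, where $\sigma_0$ is linear and $F_{a_0}$ is trivial on $\bar R$.
By Proposition 2.6, $(*)$ holds, and $\Wh f(a,1)\le1$ for all $a$.

\para{5.3.}
Now consider the row $(\dagger)$ with $h>t$. Let $r\ge1$ be the number of repeated
parts of $\CO$. The image of $R$ in $SO_N$ is $S(O_1^t\times O_2^r)$, and $z\in D$.
The group $\bar R$ is abelian of order $2^{t+r-1}$. Put
\[
 n=|\bar R|/n_\CF=\begin{cases}2^{r-1}&\text{if }t\ge1,\\
                               2^{r-2}&\text{if }t=0.\end{cases}
\]
Again replace $F$ by a sufficiently divisible power. Then $F$ is trivial on
$\bar R$, and its eigenvalues on the $\CW_\xi$ are positive integers.

\par\smallskip\noindent
(5.3.1) The set $\Xi=\{\xi\mid\CW_\xi\ne0\}$ is a single $\bar R$-orbit.

\par\smallskip
Indeed, the mean value of $\Wh f(a,1)$ over $a\in\bar R$ is
$\lp f,\Gamma_\CO\rp=1$. By Lemma 5.1 (ii), the orbit of $\xi$ contributes to it
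the mean value of $\Tr(aF,\CW_\xi)$ over the stabilizer of $\xi$. This is the
trace of $F$ on the invariants of the stabilizer, so it is an integer. It is
positive, because $\Tr(aF,\CW_\xi)$ is a coefficient of $\Wh f(a,\cdot)$, hence is
$\ge0$, and it is $>0$ for $a=1$. So there is only one orbit.

\par\smallskip\noindent
(5.3.2) We have $|\Xi|\ge n$.

\par\smallskip
By Lemma 4.3, there are $a\in R$ and $\xi\in\Xi$ fixed by $F_a$ such that the
character $\xi$ of $D^{F_a}$ satisfies $\xi(z)=-1$. Let $I\subset D$ be the
inverse image of $\{\pm1\}^r\subset SO_2^r$. The map $F_a$ is trivial on
$I/\lp z\rp$, so $I^{F_a}$ has index at most 2 in $I$. Let $i_k\in I$ be a lift of
$-1$ in the $k$-th factor. In the Clifford algebra, $i_k$ is, up to a scalar, the
product of an orthonormal basis of the sum of the two corresponding Jordan blocks.
These blocks have odd size. It follows that $g\in R$ sends $i_k$ to $i_k$ or to
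$zi_k$, according as its component in the $k$-th factor $O_2$ has determinant $1$
or $-1$. The resulting map $\bar R\to\Hom(I/\lp z\rp,\pm1)$ is surjective if
$t\ge1$, and its image has index 2 if $t=0$. Hence the conjugates of $\xi$ have at
least $n$ distinct restrictions to $I^{F_a}$. This proves (5.3.2).

\par\smallskip
Since $\bar R$ is abelian, each $R^{F_a}$ maps onto $\bar R$. So for any
$x=(a,\sigma)\in\CM_\CF$, the restriction of $\sigma$ to $D^{F_a}$ contains all
members of $\Xi$. Thus
\[
 c_x\ge|\Xi|/|\bar R|\ge1/n_\CF=c_{\rho_0}.
\]
As in 5.2, $\Wh\rho_0$ is a single pair $(a_0,\sigma_0)$, and now
$\sigma_0(1)=|\Xi|$. So $\sigma_0$ is multiplicity free on $D^{F_{a_0}}$, and
$(*)$ holds by Proposition 2.6.

\para{5.4.}
We return to an arbitrary $F$. As $F$ may be replaced by $F_a$, it is enough to
check $(*)$ for $a=1$.

Let $s\in R^F$ with $s\notin D$. By 5.2 and 5.3, $\Tr(F^m,\CW_s)=0$ for
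sufficiently divisible $m$. For such $m$ the eigenvalues of $F^m$ are positive.
Hence $\CW_s=0$, and $\Wh f(1,s)=0$.

In the case of 5.2, we have $\Tr(F^m,\CW_s)\le1$ for $s=1$ and sufficiently
divisible $m$. So this space has dimension at most one, and $F$ acts on it with
finite order. Hence $\Wh f(1,1)\le1$, which bounds the coefficients in $(*)$. In
the case of 5.3, the same argument applies to each $\CW_\xi$, and the coefficients
are bounded by Lemma 5.1 (ii). Thus $(*)$ holds for simple, simply connected
groups and all $F$.

\para{5.5.}
Finally let $G$ be arbitrary. Let $G_1$ be the product of the connected centre of
$G$ and the simply connected covering of its derived group, and let $j:G_1\to G$
be the natural isogeny. Objects attached to $G_1$ carry the index 1, except that
we identify the unipotent subgroups of the two groups.

The pull-back $\CF_1$ of $\CF$ has the same $W^0$ and $\bc$, and $\Om_1\supset\Om$.
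So it is cuspidal, and it is a product of cuspidal families of the simple factors
and a family of a torus. In particular (2.2.1) holds for $G_1$ and for $G$.
Condition $(*)$ is obvious for a torus and is preserved by direct products. For
$k$ factors permuted cyclically by $F$, it is the condition for one factor with
the map $F^k$. Hence $(*)$ holds for $\CF_1$.

For $g\in G^F$, let $j_*f_1(g)$ be the sum of $f_1(g_1)$ over all $g_1\in G_1^F$
with $j(g_1)=g$. This is a class function, because the uniform function $f_1$ is
invariant under $G^F$. Since $|G_1^F|=|G^F|$, we have
\[
 \lp j_*f_1,\rho\rp=\lp f_1,\rho\circ j\rp\ge0\qquad(\rho\in\Irr G^F).
\]
If $\rho$ is in $\CF$, all constituents of $\rho\circ j$ are in $\CF_1$. The right
side is then the mean value over $a\in\bar R_1$ of the multiplicity of $\eta$ in
$\rho(j(a),\cdot)$. This is $c_\rho$, as $\bar R_1\to\bar R$ is surjective. So
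$j_*f_1-f$ is a non-negative combination of irreducible characters.

Let $x=(a,\sigma)\in\CM$, and lift $a$ to $a_1\in R_1$. Using $(*)$ for $\CF_1$
and the equality $|D_1^{F_a}|=|D^{F_a}|$, we obtain
\[
 \lp f,K_x\rp\le\lp j_*f_1,K_x\rp
 =|R^{F_a}|\iv\sum_{t\in D_1^{F_a}}\Wh f_1(a_1,t)\,\overline{\sigma(j(t))}
 \le c_x .
\]
Thus (i) of Lemma 2.5 holds for $\CF$. Together with Proposition 1.3, this proves
Theorem 3.2.\qed

\section{Proof of Theorem 3.4}

\para{6.1.}
Let $W_J$ be a standard parabolic subgroup of a Weyl group. We say that a family
$\bc$ is \emph{smoothly induced} from a family $\bc'$ of $W_J$ if truncated
induction is a bijection $\bc'\to\bc$, or a bijection
$\bc'\otimes\sgn\to\bc\otimes\sgn$. Automorphisms of the Coxeter system preserve
the $a$-function, so we then have the following.

\par\smallskip\noindent
(6.1.1) The character induced from a member of $\bc'$ contains exactly one member
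of $\bc$, once, and no member of any other family conjugate to $\bc$ under such an
automorphism. The restriction of a member of $\bc$ contains exactly one member of
$\bc'$, once.

\begin{stm}{Lemma 6.2.}
Let $W_1$ be an irreducible Weyl group, let $\Delta_1$ be a group of automorphisms
of its Dynkin diagram, and let $\bc_1$ be a $\Delta_1$-stable family which is not
cuspidal. If $\Delta_1\ne1$, assume also that $\bc_1$ is not a staircase family.
Then $\bc_1$ is smoothly induced from a $\Delta_1$-stable family of a proper
$\Delta_1$-stable standard parabolic subgroup.
\end{stm}
\begin{proof}
For $\Delta_1=1$ this is [L1, 8.1]. Let $\Delta_1\ne1$. We are free to tensor with
$\sgn$.

In type $A_{b-1}$, we may assume that the Young diagram has two columns of the
same length $j$, since it is not a staircase. We use
$S_j\times S_{b-2j}\times S_j$, with the sign character on the outer factors.

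In type $D_n$ with $|\Delta_1|=2$, the symbols in $\bc_1$ are non-degenerate. The
reduction of [L1, 8.1] subtracts 1 from the $j$ largest entries of a symbol, and
preserves the number of entries which occur once. It gives the subgroup
$S_j\times W(D_{n-j})$ with $n-j\ge1$, the sign character of $S_j$, and a family of
non-degenerate symbols. These are stable. If $\Delta_1$ contains a triality of
$D_4$, then up to $\sgn$ the stable non-cuspidal families are those of the trivial
character and of the reflection character. They come from the trivial subgroup and
from the central node.

In type $E_6$, the non-cuspidal families are, up to $\sgn$, those of
\[
 \phi_{1,0},\quad\phi_{6,1},\quad\phi_{20,2},\quad\phi_{60,5},\quad\phi_{81,6},
 \quad\phi_{24,6},\quad\phi_{30,3},\quad\phi_{64,4}.
\]
The first six come from the sign characters of the stable subdiagrams
$\emptyset$, $A_1$, $2A_1$, $A_2+2A_1$, $A_3$, $2A_2$. The last two come from the
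cuspidal family of $D_4$ and from the partition $(3,2,1)$ for $A_5$.
\end{proof}

\para{6.3.}
Let $\CF$ be $F$-stable and not cuspidal. Choose $\phi=wF$ fixing $\CL$, $\bc$ and
the positive system of $W^0$. Then $\phi$ normalizes $\Om$. We define a set $J$ of
simple reflections of $W^0$ and a family $\bc'$ of $W_J$.

If (3.1.2) holds, we take $W_J=W^0$ and $\bc'=\bc$. Otherwise let $W_1$ be a factor
for which (3.1.2) fails. Let $\Delta$ be the group of automorphisms of $W^0$
generated by $\Om$ and $\phi$. Let $\Delta_1$ be the group induced on $W_1$ by its
stabilizer in $\Delta$. If $W_1$ is of type $A$ and its stabilizer in $\Om$ acts
trivially on it, we can arrange that $\Delta_1=1$. Indeed, if $\Delta_1\ne1$, we
multiply $\phi$ by the longest element of the product of the $\Om$-conjugates of
$W_1$. This element commutes with $\Om$ and induces the graph automorphism of
$W_1$. Now Lemma 6.2 applies. We transport its result to the $\Delta$-conjugates of
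$W_1$, and we keep the other factors unchanged.

In both cases $(J,\bc')$ is stable under $\Om$ and $\phi$, and $\bc$ is smoothly
induced from $\bc'$. Let $W'$ be the smallest parabolic subgroup of $W$ containing
$W_J\Om$. The sum of the fundamental weights of $W^0$ outside $J$ is fixed by
$W_J\Om$, so $W'\cap W^0=W_J$. The subgroup $W'$ is proper: this is clear if
$W_J\ne W^0$, and otherwise it follows from the failure of (3.1.1). Since $\phi$
normalizes $W'$, the pair $(W',\phi)$ defines an $F$-stable Levi subgroup $L$. The
pair $(\CL,\bc')$ defines an $F$-stable family $\CF'$ of $L$. As $\bc'$ determines
$\bc$, the stabilizer of $(\CL,\bc')$ in $W'$ is $W_J\Om$. We write $f'=f_{\CF'}$.

\para{6.4.}
We prove (i). In this paragraph $F$ is replaced by a sufficiently divisible power,
so that $R_L^G$ is a Harish-Chandra induction. Let $E$ and $E'$ be the characters
of Lemma 1.5 for $\CF$ and $\CF'$. By that lemma, $E$ is induced from an extension
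to $W^0\Om$ of a member of $\bc$. Likewise $E'$ is induced from an extension to
$W_J\Om$ of a member of $\bc'$.

By (6.1.1), the character of $W_\CL$ induced from $E'$ has exactly one constituent
$E''$ belonging to $\CF$, and it has multiplicity one. So
$\pr_\CF R_L^Gf'=R_{E''}$. This is a non-zero, non-negative combination of
characters in $\CF$, and hence it is not orthogonal to $f=R_E$. Therefore $E''=E$.
The same argument applies to the restriction, and we get
\[
 \pr_\CF R_L^Gf'=f,\qquad \pr_{\CF'}{}^*\!R_L^Gf=f'.
\]
Put $n_{\rho\rho'}=\lp\rho,R_L^G\rho'\rp$ for $\rho$ in $\CF$ and $\rho'$ in
$\CF'$. These are non-negative integers which satisfy
\[
 \sum_{\rho'}n_{\rho\rho'}c_{\rho'}=c_\rho,\qquad
 \sum_\rho n_{\rho\rho'}c_\rho=c_{\rho'} .
\]
If $n_{\rho\rho'}\ne0$, then $c_\rho\ge c_{\rho'}\ge c_\rho$. So this entry is 1,
and it is the only non-zero entry in its row and in its column. Hence
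$\pr_\CF R_L^G$ is a unitary map from $\CV_{\CF'}$ onto $\CV_\CF$.

This holds for all powers of $F$. In the bases of Proposition 1.3, the matrix of
the map has entries $\Tr(F^m,\Hom(A,\ind_L^GA'))$. By purity, the eigenvalues of
$F$ on these spaces have absolute value 1. Along a suitable sequence of $m$, their
$m$-th powers all tend to 1. So the matrix of multiplicities
$\dim\Hom(A,\ind_L^GA')$ is unitary, and hence it is a permutation matrix. The
resulting bijection sends $A_{E'}$ to $A_E$. It commutes with the original
Frobenius map, since the isomorphism class of $\ind_L^GA'$ does not depend on the
parabolic subgroup. This proves (i).

\para{6.5.}
We return to the original $F$ and prove (ii). Let $m$ run over the positive
integers congruent to 1 modulo a sufficiently divisible integer. Then the
$F^m$-stable members of the two families of character sheaves are the $F$-stable
ones. Define a unitary map $\Phi^{(m)}:\CV^{(m)}_{\CF'}\to\CV_\CF^{(m)}$ by
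$\chi^{(m)}_{A'}\mapsto\chi_A^{(m)}$. For large $m$ it equals $\pr_\CF R_L^G$, by
(3.3.1). It then preserves virtual characters, and so it takes irreducible
characters to irreducible characters up to sign.

Let $C^{(m)}_A$ be the operator of convolution with $\chi_A^{(m)}$ on
$\CV_\CF^{(m)}$. These operators span the algebra of all operators which are
diagonal in the basis of irreducible characters. The same holds for $L$. Hence, for
large $m$,
\begin{equation*}\tag{6.5.1}
 \bigl[\,\Phi^{(m)}C^{(m)}_{A'}(\Phi^{(m)})\iv,\ C^{(m)}_{A}\,\bigr]=0
 \qquad(A'\in\widehat L_{\CF'}^F,\ A\in\widehat G_\CF^F).
\end{equation*}
The perverse constituents of a convolution of character sheaves are character
sheaves. So, in the bases of characteristic functions, the entries of $C_A^{(m)}$
and $C_{A'}^{(m)}$ are exponential sums in $m$. The matrix of $\Phi^{(m)}$ is the
identity. It follows that (6.5.1) holds for $m=1$.

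The two diagonal algebras are maximal commutative, so $\Phi=\Phi^{(1)}$ carries one
onto the other. Thus each irreducible $\rho'$ is mapped to $\nu\rho$, with $\rho$
irreducible and $|\nu|=1$. By the remark following (3.3.1), we have
$\Phi f'=\pr_\CF R_L^Gf'$. Since $A_{E'}\mapsto A_E$, this equals $\delta f$ with
$|\delta|=1$. As $\delta$ is rational, $\delta=\pm1$. Finally
\[
 c_{\rho'}=\lp\Phi\rho',\Phi f'\rp=\nu\delta c_\rho ,
\]
which forces $\nu=\delta$. Theorem 3.4 is proved.\qed

\section{Cuspidal character sheaves}

\para{7.1.}
Let $G$ be semisimple and simply connected, and let $A$ be an $F$-stable cuspidal
character sheaf. Its family $\CF$ is cuspidal by Theorem 3.4 (i). In particular
$p$ is very good, by Lemma 4.2. The sheaf $A$ is the extension by zero of a local
system on one conjugacy class ([L2]).

By Theorem 3.2, $\Wh\chi_A(a,s)\ne0$ for some pair $(a,s)$. Changing $e$ within
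$\CO^F$, we may assume that $a=1$. Put $H=Z_G(s)$ and $\Fh=\operatorname{Lie}H$.
The group $H$ is semisimple, and $p$ is very good for it. We identify unipotent
and nilpotent elements of $H$ by a Springer isomorphism as in [T2]. The function
$Y=\chi_A(s\,\cdot\,)$ on $H_{\rm uni}^F$ comes from a cuspidal pair of $H$. By
[L5, Theorem 7.3] and [T2], such a function is orthogonal to the generalized
Gelfand-Graev characters of all orbits other than its own. So (2.3.1) shows that
the support of $A$ is the class of $su$, where $u$ corresponds to $e$.

The element $e$ is distinguished in $\Fh$, and $C=Z_R(s)$ is a finite group
isomorphic to $A_G(su)$. The sheaf $A$ corresponds to some $\tau\in\Irr C$. Its
Weil structure corresponds to an extension $\tilde\tau$ of $\tau$ to
$C\rtimes\lp F\rp$, which we normalize by
\[
 \chi_A(a,su)=q^{\dim Z_G(su)/2}\,\tilde\tau(aF)\qquad(a\in C).
\]
Regarding $x\in\CM$ as a function on pairs, put
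\[
 \{(s,\tilde\tau),x\}=|C|\iv\sum_{a\in C}\tilde\tau(aF)\,\overline{x(a,s)} .
\]
If $R$ is finite and $F$ acts trivially on it, this is Lusztig's non-abelian
Fourier matrix of $R$.

Let $Q$ be the invariant quadratic form with polar form $\kappa$. (If $p=2$, all
factors of $G$ are $SL_n$ with $n$ odd, and $Q$ is given by the second coefficient
of the characteristic polynomial.) Put
\[
 \gamma_H=q^{-\dim H/2}\sum_{y\in\Fh^F}\psi(Q(y)).
\]

\begin{stm}{Theorem 7.2.}
With the above notation,
\[
 \chi_A=\varepsilon(s)\,\gamma_H\iv\sum_{x\in\CM_\CF}\{(s,\tilde\tau),x\}\,\rho_x .
\]
Here $\varepsilon(s)=1$ unless $\CO$ has a component $A_4+A_1$ in a factor of
type $E_7$.
\end{stm}
\begin{proof}
Let $\mathsf F$ be the Fourier transform on $\Fh^F$, with kernel
$q^{-\dim H/2}\psi(\kappa(y,y'))$. Since $Y$ is cuspidal, $\mathsf FY=\zeta Y$ for
a fourth root of unity $\zeta$ ([Le]). We identify $\zeta$ by a relation in the
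Weil representation; for Weil indices in this context compare [KP]. Let
$\mathsf M$ be multiplication by $\psi\circ Q$. Completing the square gives
$\mathsf{MFMFM}=\gamma_H\mathsf F\iv$. As $Q$ vanishes on nilpotent elements,
$\mathsf MY=Y$. Hence $\zeta^3=\gamma_H$, that is, $\zeta=\gamma_H\iv$.

The element $e$ is even in $\Fh$. Put $\mathfrak p=\Fh_{\ge0}$ and
$\mathfrak u=\Fh_{\ge2}=\mathfrak p^\perp$. The orbit of $e$ meets $e+\mathfrak p$
in a single free orbit of $U_1\cap H$ ([L5], [T2]). Therefore
\[
 \zeta\,|\mathfrak u^F|\,Y(e)=\sum_{y\in\mathfrak p^F}\mathsf FY(e+y)
 =q^{-\dim H/2}|\mathfrak p^F|\sum_{y\in\mathfrak u^F}Y(y)\psi(\kappa(e,y)).
\]
Since $\dim\Fh_0=\dim Z_H(e)$, this says that
\begin{equation*}\tag{7.2.1}
 \lp Y,\Gamma_e^H\rp=\gamma_H\iv q^{-\dim Z_H(e)/2}\,Y(e).
\end{equation*}
The same holds with $F_a$ in place of $F$, for $a\in C$. The constant $\gamma_H$
does not change, because $H$ is connected. By (2.3.1),
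\[
 \Wh\chi_A(a,s)=\varepsilon(s)\gamma_H\iv\tilde\tau(aF)\qquad(a\in C).
\]
Suppose that $\Wh\chi_A(a',s')\ne0$. By 7.1, the pairs $(s',e)$ and $(s,e)$ are
conjugate under $G$, and so $s'$ is conjugate to $s$ under $R$. Hence
$\lp\chi_A,K_x\rp=\varepsilon(s)\gamma_H\iv\{(s,\tilde\tau),x\}$, and the formula
follows from Theorem 3.2. The last assertion follows from the proof of Lemma 4.2.
\end{proof}

\para{7.3.}
We conclude by explaining how the coefficients in Corollary 3.5 are computed for
an arbitrary character sheaf $A$ in a cuspidal family. For $x=(a,\sigma)$,
(2.3.1) gives
\[
 \lp K_x,\chi_A\rp=|R^{F_a}|\iv\sum_{s\in R^{F_a}}\varepsilon(s)\,\sigma(s)\,
 \lp\Gamma_e^{H},\chi_A(a,s\,\cdot\,)\rp_{H^{F_a}},\qquad H=Z_G^0(s).
\]
The character formula [L2, Theorem 8.5] expresses $\chi_A(a,s\,\cdot\,)$ on
unipotent elements by generalized Green functions of $H$. Their inner products
with $\Gamma_e^H$ are given by [L5, Theorem 7.3]. That formula is valid for these
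groups by [T2], since $p$ is very good for a group which has a cuspidal family. It
involves the output of the algorithm for generalized Green functions, and one
fourth root of unity for each cuspidal pair. This root of unity is given by
(7.2.1), applied to the derived group of the Levi subgroup carrying the pair; for
regular classes it was found in [DLM]. The same computation with $f$ in place of
$\chi_A$ determines the set $\CM_\CF$. Thus Corollary 3.5 expresses every entry of
the character table of $G^F$ in terms of generalized Green functions.

\end{document}
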